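# A short proof of the inverse theorem for the Gowers norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short, self-contained proof of the Green–Tao–Ziegler inverse theorem for the $U^{s+1}[N]$ norm, for every $s$. The proof uses no sumset theory, equidistribution theory of nilsequences, bracket polynomials, nilspace theory or ergodic structure theorem.

## 1. Introduction

For a function $f$ on $[N]=\{1,\dots,N\}$, extend $f$ by zero to $\mathbb Z/\tilde N$, where $\tilde N\ge 2^nN$, and put
$$\|f\|_{U^n[N]}=\|f\|_{U^n(\mathbb Z/\tilde N)}\big/\|1_{[N]}\|_{U^n(\mathbb Z/\tilde N)}.$$
This does not depend on $\tilde N$. An *$s$-step nilmanifold* is a quotient $G/\Gamma$, where $G$ is a connected, simply connected nilpotent Lie group of step at most $s$ and $\Gamma$ is a discrete cocompact subgroup. Let $\mathbb D$ be the closed unit disc.

**Theorem.** *Let $s\ge1$ and $0<\delta\le1$. There are constants $L,c>0$ and a finite set $\mathcal M$ of $s$-step nilmanifolds, each with a smooth Riemannian metric, with the following property. If $N\ge1$ and $f:[N]\to\mathbb D$ satisfies $\|f\|_{U^{s+1}[N]}\ge\delta$, then there are $G/\Gamma\in\mathcal M$, $g\in G$, $x\in G/\Gamma$ and an $L$-Lipschitz function $F:G/\Gamma\to\mathbb D$ such that*
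$$\big|\mathbb E_{n\in[N]}f(n)\overline{F(g^nx)}\big|\ge c.$$

### Previous proofs

The case $s=2$ is due to Green and Tao [GT1], building on Gowers [Go]. The general case has three lines of proof.

- Green, Tao and Ziegler [GTZ] proved it in about 140 pages, using Freiman-type theorems and the quantitative equidistribution theory of [GT2]. Leng, Sah and Sawhney [LSS] developed this method to obtain quasipolynomial bounds.
- Manners [M] gave a different proof, the first with reasonable bounds, by classifying approximate polynomials.
- Szegedy [S2] and Candela–Szegedy [CS2] gave qualitative proofs in an ultraproduct. These rest on the structure theory of compact nilspaces [ACS, GMV], and [CS2] also uses the structure theorem for cubic couplings [CS1]. This approach now gives correlation with nilsequences on all finite abelian groups [CGS].

Peluse [P] recently shortened the proof of the analogous theorem for $U^4(\mathbb F_p^n)$.

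### What is new

The contribution is the proof. Like [GTZ], it gives no explicit bounds. It follows the outline of Host–Kra [HK], Ziegler [Z] and Szegedy: build a tower of torus extensions, then lift a transitive group up the tower. Four direct arguments replace the general theories previously used to carry this out.

1. Higher-order characters are found by evaluating one Gowers inner product in two ways (Proposition 4). No theory of compact extensions or cubic couplings is needed.
2. All the equidistribution and conditional independence that we need comes from one Cauchy–Schwarz argument (Lemma 5).
3. One lemma straightens a merely measurable cocycle relative to a factor (Lemma 6). It replaces the continuity, cocycle rigidity and inverse limit theorems of nilspace theory.
4. The polynomial orbit is built together with the group (Proposition 9). No stability theorem for approximate morphisms is needed.

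Several ideas are borrowed, and all are proved here in the form used. The $\sigma$-algebras $\mathcal Z_k$, higher-order characters, the fact that they generate $\mathcal Z_k$, and their study through integral operators are due to Szegedy [S1, S2]. Proposition 4 parallels the commutativity and connectedness of the structure groups in [HK]. Averaging cocycles over a three-point grid comes from [ACS]. Lifting translations goes back to Conze and Lesigne; see [HK, Z, ACS]. Lemma 10 is a version of the lifting trick in [GTZ, Appendix C].

Besides standard analysis and Lie theory, we use Loeb measure, the two Cauchy–Schwarz inequalities in §2, and two classical facts:

- **(Iwasawa [I], Gleason [Gl].)** If a locally compact group $H$ has a central torus $T$ such that $H/T$ is a Lie group, then $H$ is a Lie group.
- **(Mal'cev [Ma].)** A nilmanifold is determined up to isomorphism by the finitely generated nilpotent group $\Gamma$. Hence there are only countably many nilmanifolds.

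## 2. The ultraproduct

Write $\mathbb T=\mathbb R/\mathbb Z$, $e(t)=e^{2\pi it}$ and $T_hf=f(\cdot+h)$. Fix a nonprincipal ultrafilter on an infinite set of primes. All limits in $p$ are taken along it. Let $A$ be the ultraproduct of the fields $\mathbb Z/p$; it is a field of characteristic zero. Each $A^m$ carries its Loeb probability measure, which has the following standard properties [ES].

- A limit of maps from $(\mathbb Z/p)^m$ to a compact metric space is measurable.
- Every measurable $f:A^m\to\mathbb D$ agrees a.e. with a limit of $\mathbb D$-valued maps $f_p$, and $\int f=\lim\mathbb Ef_p$.
- Surjective affine maps $A^m\to A^n$ preserve measure.
- Fubini's theorem holds on $A^{m+n}$, although its $\sigma$-algebra is larger than the product $\sigma$-algebra.

All $\sigma$-algebras are taken modulo null sets, and $\mathcal A$ denotes the full one on $A$. We often use two consequences of Fubini's theorem.

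*Averaging.* If $W$ is bounded and measurable, and $W(\cdot,t)$ lies in a fixed closed subspace of $L^2$ for a.e. $t$, then so does $\int W(\cdot,t)\,dt$. To see this, test against the orthogonal complement.

*Ergodicity.* A function that is a.e. invariant under each translation is a.e. constant.

For $n\ge1$, the Gowers inner product of bounded functions $f_\omega$, $\omega\in\{0,1\}^n$, is
$$\langle f_\omega\rangle=\int\prod_\omega\mathcal C^{|\omega|}f_\omega(x+\omega\cdot h)\,dx\,dh,$$
where $\mathcal C$ is complex conjugation. It equals $\|f\|_{U^n}^{2^n}$ when every $f_\omega$ is $f$. Repeated use of Cauchy–Schwarz gives the familiar bounds
$$|\langle f_\omega\rangle|\le\prod_\omega\|f_\omega\|_{U^n},\tag{1}$$
$$\Big|\int f(y_1+\dots+y_n)\prod_{i=1}^nW_i(y)\,dy\Big|\le\|f\|_{U^n},\tag{2}$$
where $|W_i|\le1$ and $W_i$ does not depend on $y_i$.

Let $\mathcal S_n$ be the $\sigma$-algebra on $A^n$ generated by the measurable functions that omit some variable. Define $\mathcal Z_k\subset\mathcal A$ by declaring $f$ to be $\mathcal Z_k$-measurable when $f(y_1+\dots+y_{k+1})$ is $\mathcal S_{k+1}$-measurable. These $\sigma$-algebras are translation invariant and increasing, and $\mathcal Z_0$ is trivial.

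**Lemma 1.** *For bounded $f_\omega$, the dual function $x\mapsto\int_{A^{k+1}}\prod_{\omega\ne0}f_\omega(x+\omega\cdot h)\,dh$ is $\mathcal Z_k$-measurable. A bounded $f$ has $\|f\|_{U^{k+1}}=0$ if and only if $\mathbb E(f|\mathcal Z_k)=0$.*

*Proof.* Put $x=\sum y_i$ and $h_i=z_i-y_i$. For fixed $z$, each factor omits some $y_i$, so averaging gives the first claim. If $\mathbb E(f|\mathcal Z_k)=0$, then $f$ is orthogonal to all dual functions, so its norm vanishes. The converse follows from (2). ∎

**Lemma 2.** *Let $\mathcal Y$ be a translation-invariant $\sigma$-algebra on $A^m$. Let $\theta:A^m\to\mathbb T$ be measurable, with $T_h\theta-\theta$ $\mathcal Y$-measurable for every $h$. Then either $\theta$ is $\mathcal Y$-measurable or $\mathbb E(e(\theta)|\mathcal Y)=0$.*

*Proof.* The function $e(-\theta)\,\mathbb E(e(\theta)|\mathcal Y)$ is translation invariant, hence constant. ∎

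For a function $u$ from $A$ to an abelian group, put
$$\partial^nu(x;h)=\sum_{\omega\in\{0,1\}^n}(-1)^{|\omega|}u(x+\omega\cdot h).$$
A polynomial $P\in A[t]$ defines a map $[P]:A\to\mathbb T$ by $[P](x)=\lim P_p(x_p)/p$. By Weyl differencing, $\int e([P])=0$ unless $P$ is constant.

**Lemma 3.** *If $u:A\to\mathbb T$ is measurable and $\partial^{k+1}u=0$ a.e., then $u=c+[P]$ a.e., with $c\in\mathbb T$ and $\deg P\le k$. In particular, $u$ is constant if $\int e(u)\ne0$.*

*Proof.* The case $k=0$ is clear. Write $e(u)=\lim\phi_p$ with $|\phi_p|\le1$. If $k=1$, then $\|\phi_p\|_{U^2}\to1$. So $\phi_p$ has a Fourier coefficient whose modulus tends to $1$, and the claim follows.

Let $k\ge2$. Consider the set of $h$ for which $T_hu-u=c_h+[P_h]$ with $\deg P_h<k$. It is a subgroup, and by induction it is conull, so it is all of $A$. The coefficient $a(h)$ of $t^{k-1}$ in $P_h$ is uniquely determined and additive in $h$.

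For $h\in\mathbb Z/p$, choose a polynomial $Q$ of degree less than $k$ that maximises
$$\big|\mathbb E_x\phi_p(x+h)\overline{\phi_p(x)}e(-Q(x)/p)\big|,$$
and let $a_p(h)$ be its coefficient of $t^{k-1}$. By orthogonality, $a(h)=(a_p(h_p))_p$ for every $h\in A$. Hence $a_p$ is additive for a set of $p$ in the ultrafilter, and $a(h)=\alpha h$ for some $\alpha\in A$. Now $\partial^k(u-[\alpha t^k/k])=0$, and induction applies. ∎

## 3. Characters

Let $k\ge1$ and $\mathcal B=\mathcal Z_{k-1}$. A *character of degree $k$* is a $\mathcal Z_k$-measurable map $\theta:A\to\mathbb T$ such that:

- $T_h\theta-\theta$ is $\mathcal B$-measurable for every $h$;
- $\partial^{k+1}\theta$ is measurable for the $\sigma$-algebra $\mathcal B_C$ generated by $\mathcal B$-measurable functions of the vertices $x+\omega\cdot h$.

The characters form a group. It contains all $\mathcal B$-measurable maps to $\mathbb T$, which we call *trivial* characters. By Lemma 2, a nontrivial character satisfies $\mathbb E(e(\theta)|\mathcal B)=0$.

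**Proposition 4.** *(a) The characters of degree $k$ generate $\mathcal Z_k$. Hence the functions $e(\theta)$ span a dense subspace of $L^2(\mathcal Z_k)$.*

*(b) The group of characters of degree $k$ modulo the trivial ones is torsion-free.*

*Proof of (a).* Suppose the characters generate $\mathcal Y\ne\mathcal Z_k$. Take a bounded, nonzero, $\mathcal Z_k$-measurable $f$ with $\mathbb E(f|\mathcal Y)=0$. By Lemma 1, $\|f\|_{U^{k+1}}>0$.

Let $\mathfrak A$ be the space of Hilbert–Schmidt operators on $L^2(A)$ whose kernel $K$ is such that $x\mapsto K(x,x+t)$ is $\mathcal B$-measurable for a.e. $t$. It is closed in Hilbert–Schmidt norm and under adjoints. It is also closed under left multiplication by $bT_h$, for $b\in L^\infty(\mathcal B)$ and $h\in A$. Finally, it is closed under products: truncate the kernels and apply averaging to
$$(KK')(x,x+t)=\int K(x,x+r)K'(x+r,x+t)\,dr.$$

For $h\in A^k$ put $\Phi_h(x)=\prod_{\omega\ne0}\mathcal C^{|\omega|}f(x+\omega\cdot h)$, and let
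$$K(x,y)=\int\overline{\Phi_h(x)}\,\Phi_h(y)\,dh.$$
This bounded kernel is an average of positive rank-one kernels, and $K(x,x+t)$ is a dual function of order $k$ for each $t$. So $K$ is a positive element of $\mathfrak A$. Moreover
$$\langle Kf,f\rangle=\|f\|_{U^{k+1}}^{2^{k+1}}>0.$$

An eigenfunction $\phi$ of $K$ with positive eigenvalue is bounded. It is $\mathcal Z_k$-measurable, because $K\phi$ is a dual function of order $k+1$. It has $\|\phi\|_{U^{k+1}}>0$, by (1) applied to $\langle K\phi,\phi\rangle$.

The projection onto each such eigenspace has finite rank. It lies in $\mathfrak A$, being a Hilbert–Schmidt limit of operators $Kq(K)$ with $q$ a polynomial. One of these projections does not annihilate $f$. Among the orthogonal projections $Q\in\mathfrak A$ below it with $Qf\ne0$, choose one of least rank. Then $Q\mathfrak AQ=\mathbb CQ$, since otherwise the spectral projections of a non-scalar self-adjoint element would split $Q$.

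Let $\phi_1,\dots,\phi_r$ be an orthonormal basis of the range of $Q$. Each $QbT_hQ$ is a multiple of $Q$, so
$$\mathbb E(\phi_i\overline{T_h\phi_j}\,|\,\mathcal B)=\delta_{ij}\,\mathbb E(\phi_1\overline{T_h\phi_1}\,|\,\mathcal B)\qquad\text{for all }h.\tag{3}$$

Suppose $r\ge2$. Let $I$ be the Gowers inner product of order $k+1$ with $\phi_1$ on the face $\omega_1=0$ and $\phi_2$ on the face $\omega_1=1$. Integrating in $h_1$ last, and using (3) and Lemma 1, we get
$$I=\int\|\phi_1\overline{T_h\phi_2}\|_{U^k}^{2^k}\,dh=0.$$
Integrating in $h_2$ last instead expresses $I$ as an average of inner products of order $k$ of the functions $\phi_1\overline{T_h\phi_1}$ and $\phi_2\overline{T_h\phi_2}$. By (3), their difference has zero $U^k$ norm. So (1) lets us replace the second by the first, which gives $I=\|\phi_1\|_{U^{k+1}}^{2^{k+1}}>0$. This contradiction shows that $r=1$.

Write $\phi=\phi_1$, so that $\langle f,\phi\rangle\ne0$. Since $Q\in\mathfrak A$, the function $\phi\overline{T_t\phi}$ is $\mathcal B$-measurable for a.e. $t$. For any fixed $h$, average the identity
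$$\phi\overline{T_h\phi}\,|T_t\phi|^2=(\phi\overline{T_t\phi})\cdot\overline{T_h(\phi\overline{T_{t-h}\phi})}$$
over $t$. This shows that $\phi\overline{T_h\phi}$ is $\mathcal B$-measurable for every $h$. In particular, so is $|\phi|$.

By ergodicity there are $t_0=0,t_1,t_2,\dots$ such that for a.e. $x$ some $\phi(x+t_i)$ is nonzero. Let $e(\theta(x))$ be the phase of the first nonzero one. Then $\phi=|\phi|e(\theta)$, the map $\theta$ is $\mathcal Z_k$-measurable, and each $T_h\theta-\theta$ is $\mathcal B$-measurable. Also
$$\int e(\partial^{k+1}\theta)\prod_\omega|\phi|(x+\omega\cdot h)\,dx\,dh=\|\phi\|_{U^{k+1}}^{2^{k+1}}>0.$$
So $\partial^{k+1}\theta$ is $\mathcal B_C$-measurable, by Lemma 2 on $A^{k+2}$. Thus $\theta$ is a character and $\phi$ is $\mathcal Y$-measurable. This contradicts $\langle f,\phi\rangle\ne0$.

*Proof of (b).* Let $\theta$ be a character with $m\theta$ trivial, where $m\ge1$. Use coordinates $(x,y,h_1,\dots,h_k)$ on $A^{k+2}$. Let $\mathcal L$ be generated by the $\mathcal B$-measurable functions of nonzero linear forms. It is preserved by invertible linear substitutions. The function
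$$\partial^k\theta(x;h)-\partial^k\theta(y;h)=\partial^{k+1}\theta(x;h,y-x)$$
is $\mathcal L$-measurable. Hence so is
$$\partial^k\theta(x;mh_1,h_2,\dots,h_k)=\sum_{j=0}^{m-1}\big(\partial^k\theta(x+jh_1;h)-\partial^k\theta(y;h)\big)+\partial^k(m\theta)(y;h).$$
Replacing $h_1$ by $h_1/m$, we see that $\partial^k\theta(x;h)$ is $\mathcal L$-measurable.

Let $\mathcal S$ be generated by the functions that omit some $h_i$. We claim that $\mathcal L\subset\mathcal S$. Indeed, a linear form either omits some $h_i$ or is a sum $(a_1h_1+\ell(x,y))+a_2h_2+\dots+a_kh_k$ of $k$ independent forms. In the second case the definition of $\mathcal Z_{k-1}$ applies.

Every term of $\partial^k\theta(x;h)$ except $\pm\theta(x+h_1+\dots+h_k)$ omits some $h_i$. So this term is $\mathcal S$-measurable too. By (2), $\|e(\theta)\|_{U^k}\ne0$, and therefore $\theta$ is trivial. ∎

## 4. Towers

A *tower of height $k$* is a tuple $\pi=(\theta_1,\dots,\theta_k)$ of maps $\theta_j:A\to\mathbb T^{d_j}$, with $d_j\ge0$, such that:

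- **(T1)** for each nonzero $\xi\in\mathbb Z^{d_j}$, the map $\xi\cdot\theta_j$ is a nontrivial character of degree $j$;
- **(T2)** $\partial^{j+1}\theta_j$ agrees a.e. with a Borel function of the values of $\theta_1,\dots,\theta_{j-1}$ at the vertices.

We write $\mathcal X\subset\mathcal Z_k$ for the $\sigma$-algebra generated by $\pi$. For the tower of height $0$ it is trivial.

Fix $n\ge1$. Let $V=\{0,1,2\}^n$ be the *grid* and $C=\{0,1\}^n\subset V$ the *cube*. Use coordinates $x$ and $h_{i,1},h_{i,2}$ ($1\le i\le n$) on $A^{2n+1}$. Set $h_{i,0}=0$ and
$$x_v=x+\sum_ih_{i,v_i}\qquad(v\in V).$$
For $U\subset V$ and $\mathcal Y\subset\mathcal A$, let $\mathcal Y_U$ be generated by the $\mathcal Y$-measurable functions of the individual points $x_v$, $v\in U$. Write $\pi_U=(\pi(x_v))_{v\in U}$, and similarly for other maps. We identify functions on $A^{n+1}$ with functions of $(x,h_{\cdot,1})$.

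Let $|v|$ be the number of nonzero coordinates of $v$. Write $w\le v$ if $w$ is obtained by setting some coordinates of $v$ to zero. A *down-set* is a subset of $V$, possibly empty, that is closed under this operation. Call the random variable $\theta_j(x_v)$ *free* if $|v|\le j$.

**Lemma 5.** *Let $\pi$ be a tower and let $D,D'$ be down-sets.*

*(a) The free variables with $v\in D$ generate $\mathcal X_D$.*

*(b) The free variables with $v\notin D$ are jointly uniformly distributed, and jointly independent of $\mathcal A_D$.*

*(c) If $W$ is bounded and $\mathcal X_{D'}$-measurable, then $\mathbb E(W|\mathcal A_D)$ is $\mathcal X_{D\cap D'}$-measurable.*

*Proof.* (a) If $|v|>j$, apply (T2) to a $(j+1)$-dimensional subcube with top vertex $v$. This expresses $\theta_j(x_v)$ through $\theta_j(x_w)$ with $w<v$ and $\theta_i(x_w)$ with $i<j$, $w\le v$. Now use induction.

(b) We must show that
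$$\int\prod_{w\in D}f_w(x_w)\prod_{j}\ \prod_{v\notin D,\ |v|\le j}e\big(\xi_{j,v}\cdot\theta_j(x_v)\big)=0$$
whenever the $f_w$ are bounded and some $\xi_{j,v}$ is nonzero. Among the pairs with $\xi_{j,v}\ne0$, take $j$ maximal and then $v$ maximal.

Suppose $v\ne0$. Fix all variables except the $|v|$ variables $h_{i,v_i}$ with $v_i\ne0$. Each factor at a vertex $w\not\ge v$ omits one of these. No $w\ge v$ lies in $D$, and for such $w$ the difference $x_w-x_v$ is fixed. So the factors at the vertices $w\ge v$ have product $\psi(x_v)$, where $\psi$ is $e(\xi_{j,v}\cdot\theta_j)$ times a $\mathcal Z_{j-1}$-measurable function.

By (T1), $\mathbb E(\psi|\mathcal Z_{j-1})=0$. Since $|v|\le j$, Lemma 1 gives $\|\psi\|_{U^{|v|}}=0$, and the integral vanishes by (2). If $v=0$, fix all variables except $x$ and use $\int\psi=0$.

(c) By (a), $W$ is a function of the free variables in $D'$. By (b), conditioning on $\mathcal A_D$ integrates out those that are not in $D$. ∎

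For a bounded function $W$ on the cube or the grid, let $MW(x)$ be its integral over all the $h$ variables. Thus $MW=\mathbb E(W|\mathcal A_{\{0\}})$. Call $\mathcal Y\subset\mathcal A$ *stable* if $MW$ is $\mathcal Y$-measurable whenever $W$ is bounded and $\mathcal Y_V$-measurable. The $\sigma$-algebra of a tower is stable, by Lemma 5(c). Each $\mathcal Z_k$ is stable, by translation invariance and averaging applied to products of functions of the vertices.

## 5. Straightening cocycles

A *cocycle* is a measurable map $\sigma:A^{n+1}\to\mathbb T$ that satisfies, in each of the $n$ directions,
$$\sigma(x;\dots,a+b,\dots)=\sigma(x;\dots,a,\dots)+\sigma(x+a;\dots,b,\dots)\quad\text{a.e.}$$
Every $\partial^nu$ is a cocycle, and a constant cocycle is zero.

If $v,w\in V$ differ in every coordinate, let $[v,w]$ be the subcube with root $v$ and opposite corner $w$. For any function $\sigma$ on $A^{n+1}$, write
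$$\sigma[v,w]=\sigma\big(x_v;(h_{i,w_i}-h_{i,v_i})_i\big).$$
Let $\mathbf 0,\mathbf 1,\mathbf 2$ be the constant vectors and $\mathbf e_j$ the unit vectors. Let $w^j=(2,\dots,2,1,\dots,1)$, with $j$ twos. Applying the cocycle identity in one direction at a time gives
$$\sigma[\mathbf 0,w^i]-\sigma[\mathbf 0,\mathbf 1]=\sum_{j\le i}\sigma[\mathbf e_j,w^j]\qquad(1\le i\le n),\tag{4}$$
$$\sigma[\mathbf 0,\mathbf 1]=\sum_{\omega\in C}(-1)^{|\omega|}\sigma[\omega,\mathbf 2].\tag{5}$$
For each fixed $x$, the cube $[\mathbf e_j,w^j]$ is uniformly distributed in $A^{n+1}$. For each fixed $(x,h_{\cdot,1})$, the cube $[\omega,\mathbf 2]$ has root $x_\omega$ and uniformly distributed sides.

For $\mathbb T$-valued $u$, put $\|u\|=\int|e(u)-1|$.

**Lemma 6.** *Let $\mathcal X$ be the $\sigma$-algebra of a tower $\pi$, and let $\mathcal Y\supset\mathcal X$ be stable. Let $\sigma$ be a $\mathcal Y_C$-measurable cocycle. Suppose $\|\sigma-\tau\|\le\varepsilon$ for some $\mathcal X_C$-measurable $\tau$, where $\varepsilon>0$ is small enough in terms of $n$ alone. Then there is a $\mathcal Y$-measurable $u:A\to\mathbb T$ with $\|u\|=O_n(\sqrt\varepsilon)$ such that $\sigma-\partial^nu$ is $\mathcal X_C$-measurable.*

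*In particular, if $\mathcal X$ is trivial, then $\sigma=\partial^nu$.*

*Proof.* We first make the approximation hold at almost every root, then at almost every cube, and then make it exact. Implied constants depend only on $n$.

**Step 1: almost every root.** Put $S=e(\sigma)$. For a function $R$ on $A^{n+1}$, abbreviate $R[\mathbf 0,\mathbf 1]$ to $R$ and $R[\mathbf 0,\mathbf 2]$ to $R'$. Let $W_0=e(\sum_{j\le n}\tau[\mathbf e_j,w^j])$. By (4), $M|S'\bar S-W_0|\le n\varepsilon$ a.e.

Consider the down-set $D=C\cup\{0,2\}^n$, and put $Q=\mathbb E(W_0|\mathcal A_D)$. By Lemma 5(c), $Q$ is a Borel function of $\pi_D$. Since $S'\bar S$ is $\mathcal A_D$-measurable, Jensen's inequality gives
$$M|S'\bar S-Q|\le n\varepsilon\quad\text{a.e.}\tag{6}$$

Choose a uniformly dense sequence $(r_m)$ among the continuous $\mathbb D$-valued functions on the torus in which $\pi_C$ takes values. Put $R_m=r_m(\pi_C)$. Fix a typical $x$, and then fix a suitable $h_{\cdot,1}$ in (6). This shows that $S(x;\cdot)$ is within $n\varepsilon$ in $L^1$ of a $\mathbb D$-valued Borel function of $\pi_C$. So $M|S-R_m|(x)\le2n\varepsilon$ for some $m$. For this $m$,
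$$M|R_m'\bar R_m-Q|(x)\le5n\varepsilon.\tag{7}$$

The left side of (7) is an $\mathcal X$-measurable function of $x$. So the least $m=m(x)$ satisfying (7) is $\mathcal X$-measurable, and $R(x;h)=R_{m(x)}(x;h)$ is $\mathcal X_C$-measurable. By (6) and (7),
$$M\big|(R'\bar S')(\bar RS)-1\big|\le6n\varepsilon.$$
The two bracketed factors are independent given $x$. Hence the $\mathcal Y$-measurable function $a=M(S\bar R)$ satisfies $|a|^2\ge1-6n\varepsilon$ a.e.

The function $a_0=M(e(\tau)\bar R)$ is $\mathcal X$-measurable, and $\|a-a_0\|_1\le\varepsilon$. Multiplying $R$ by the phase of $a_0(x)$, we may assume $a_0\ge0$. Define $u_1$ by $e(u_1)=a/|a|$. Then $\|u_1\|=O(\varepsilon)$, and
$$M|S-e(u_1(x))R|^2\le2-2|a|=O(\varepsilon)\quad\text{a.e.}\tag{8}$$

**Step 2: almost every cube.** Put $\sigma_1=\sigma-\partial^nu_1$. By (5),
$$\sigma_1=\sum_\omega(-1)^{|\omega|}\big(\sigma[\omega,\mathbf 2]-u_1(x_\omega)\big).$$
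Let $W_1=\prod_\omega\mathcal C^{|\omega|}R[\omega,\mathbf 2]$. Applying (8) at each root $x_\omega$ gives
$$\int|e(\sigma_1)-W_1|\,dh_{\cdot,2}=O(\sqrt\varepsilon)\quad\text{a.e.}$$
Since $\sigma_1$ is $\mathcal A_C$-measurable, it follows that $|e(\sigma_1)-\mathbb E(W_1|\mathcal A_C)|=O(\sqrt\varepsilon)$ a.e. This conditional expectation is $\mathcal X_C$-measurable by Lemma 5(c). Write $e(\tau_1)$ for its phase. Then
$$\sigma_1=\tau_1+\eta\pmod 1,$$
where $\eta$ is real-valued and $\mathcal Y_C$-measurable, with $\|\eta\|_\infty=O(\sqrt\varepsilon)$.

**Step 3: exactness.** Consider the real-valued function
$$Z=\eta[\mathbf 0,\mathbf 1]-\sum_\omega(-1)^{|\omega|}\eta[\omega,\mathbf 2].$$
By (5) for $\sigma_1$, its reduction modulo $1$ is $\mathcal X_V$-measurable. Since $|Z|<1/2$, the function $Z$ itself is $\mathcal X_V$-measurable.

Put $u_2=M\eta$. It is $\mathcal Y$-measurable and of size $O(\sqrt\varepsilon)$, and
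$$\int Z\,dh_{\cdot,2}=\eta-\partial^nu_2.$$
The right side is $\mathcal A_C$-measurable, so it equals $\mathbb E(Z|\mathcal A_C)$. It is therefore $\mathcal X_C$-measurable by Lemma 5(c). Take $u=u_1+u_2$. ∎

**Proposition 7.** *Any finitely many functions in $L^2(\mathcal Z_k)$ can be approximated arbitrarily well by functions measurable with respect to a single tower of height $k$.*

*Proof.* We induct on $k$; the case $k=0$ is trivial. By Proposition 4(a), it suffices to treat functions $e(\psi_1),\dots,e(\psi_r)$, where the $\psi_l$ are characters of degree $k$. By Proposition 4(b), their classes generate a free abelian group. Choose characters $\theta=(\theta^1,\dots,\theta^d)$ representing a basis, and write
$$\psi_l=\xi_l\cdot\theta+b_l,$$
with $\xi_l\in\mathbb Z^d$ and $b_l$ trivial.

Let $\varepsilon>0$ be small. Each $e(\partial^{k+1}\theta^i)$ can be approximated by finite sums of products of bounded $\mathcal Z_{k-1}$-measurable functions of the vertices. So by induction there is a tower $\pi$ of height $k-1$ such that each $\partial^{k+1}\theta^i$ is within $\varepsilon$ of an $\mathcal X_C$-measurable map, and each $b_l$ is within $\varepsilon$ of an $\mathcal X$-measurable map.

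Apply Lemma 6 to each $\partial^{k+1}\theta^i$, with $\mathcal Y=\mathcal Z_{k-1}$. We obtain trivial characters $u=(u^1,\dots,u^d)$, of size $O_k(\sqrt\varepsilon)$, such that $(\pi,\theta-u)$ is a tower. Finally,
$$\psi_l=\xi_l\cdot(\theta-u)+b_l+\xi_l\cdot u.$$
The $\xi_l$ do not depend on $\varepsilon$, so the error tends to zero with $\varepsilon$. ∎

## 6. Towers are nilmanifolds

A *filtered nilmanifold of degree at most $k$* is a nilmanifold $G/\Gamma$ with closed connected subgroups
$$G=G_0=G_1\supset G_2\supset\cdots,\qquad G_{k+1}=\{1\},$$
such that $[G_i,G_j]\subset G_{i+j}$ and $\Gamma\cap G_i$ is cocompact in $G_i$. Write $\mathfrak g_i$ for the Lie algebra of $G_i$. Write $o$ for the identity coset in $G/\Gamma$ or in any of its powers.

A *polynomial* is a map $g(t)=\exp\sum_it^iX_i$ from $\mathbb R$ to $G$, with $X_i\in\mathfrak g_i$. By the Baker–Campbell–Hausdorff formula, the polynomials form a simply connected nilpotent Lie group $\mathcal P$ under pointwise multiplication. Those with $X_i\in\mathfrak g_{i+1}$ for all $i$ form a subgroup $\mathcal P^+$.

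A *face of codimension $i$* of $C$ or $V$ is a subset obtained by fixing $i$ coordinates. For a face $F$, let $g^F$ be the tuple equal to $g$ on $F$ and to $1$ elsewhere.

The maps $\omega\mapsto q(\omega)X$, with $X\in\mathfrak g_i$ and $q$ a real polynomial of degree at most $i$, span a Lie subalgebra of $\mathfrak g^C$. Let $G^{[n]}\le G^C$ be its exponential. This group contains $g^F$ whenever $g\in G_{\operatorname{codim}F}$. It also contains $(g(t+\omega\cdot h))_\omega$ for every polynomial $g$.

**Lemma 8.** *(a) For any subgroup $\Delta\le G$, the group $G^{[n]}\cap\Delta^C$ is generated by the elements $g^F$ with $g\in\Delta\cap G_{\operatorname{codim}F}$.*

*(b) The orbit $G^{[n]}o$ is compact.*

*(c) The group $\Lambda^+=\{g\in\mathcal P^+:g(\mathbb Z)\subset\Gamma\}$ is discrete and cocompact in $\mathcal P^+$.*

*Proof.* List the vertices of $C$ in order of nondecreasing $|\omega|$, and put $F_\omega=\{v\in C:v\ge\omega\}$. Every $b\in G^{[n]}$ has $\log b=\sum_\omega1_{F_\omega}X_\omega$ with $X_\omega\in\mathfrak g_{|\omega|}$. Let $B_\omega$ be the subgroup of those $b$ that are trivial at all vertices listed before $\omega$. For such $b$ the earlier coefficients vanish, so $b_\omega=\exp X_\omega$.

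Evaluation at $\omega$ therefore maps $B_\omega$ onto $G_{|\omega|}$. It has the section $g\mapsto g^{F_\omega}$, and its kernel is the next subgroup in the chain. Induction along the chain proves (a). It also shows that $G^{[n]}\cap\Gamma^C$ is cocompact in $G^{[n]}$, which gives (b).

For (c), discreteness holds because a polynomial is determined by its values at $0,\dots,k$. Cocompactness follows from the same chain argument, using the points $i=0,1,\dots,k$ and the sections $g\mapsto g^{\binom ti}$, $g\in G_{i+1}$. ∎

**Proposition 9.** *For every tower of height $k$ there are a filtered nilmanifold $Y=G/\Gamma$ of degree at most $k$ and polynomials $g_p$ such that $t\mapsto g_p(t)\Gamma$ is $p$-periodic on $\mathbb Z$, and the limit $\nu:A\to Y$ of these maps has the following properties.*

*(i) It generates the same $\sigma$-algebra as the tower.*

*(ii) For every grid $V$ and face $F\subset V$, the law of $\nu_V$ is invariant under $g^F$ for all $g\in G_{\operatorname{codim}F}$.*

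*Proof.* For $k=0$, take a point. Let $k\ge1$, and suppose that $Y$, $g_p$ and $\nu$ have been constructed for the first $k-1$ levels. Let $\mathcal X$ be the $\sigma$-algebra of those levels, and let $\theta:A\to\mathbb T^d$ be the last level.

In Steps 1–5 we take $n=k+1$. By (T2),
$$\partial^n\theta=\rho(\nu_C)$$
for a Borel map $\rho:Y^C\to\mathbb T^d$. By (ii), the law of $\nu$ is the invariant measure on $Y$. The law $\mu$ of $\nu_C$ is carried by the compact orbit $G^{[n]}o$, because $\nu$ is a limit of polynomial orbits. It is $G^{[n]}$-invariant by (ii) and Lemma 8(a).

For $t\in(\mathbb T^d)^C$, write $\partial t=\sum_\omega(-1)^{|\omega|}t_\omega$.

**Step 1: the group of lifts.** Consider pairs $(g,u)$, where $g\in G$ and $u:Y\to\mathbb T^d$ is Borel, taken modulo null sets. They act on $Y\times\mathbb T^d$ by
$$(z,t)\mapsto(gz,t+u(z)).$$
With convergence in measure for $u$, they form a separable metrisable topological group. For $1\le i\le n$, let $H_i$ consist of the pairs with $g\in G_i$ such that
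$$\rho(g^Fq)-\rho(q)=\sum_{\omega\in F}(-1)^{|\omega|}u(q_\omega)\qquad\text{for }\mu\text{-a.e. }q,\tag{9}$$
for every face $F\subset C$ of codimension $i$.

Condition (9) says that $(g,u)^F$ preserves the function $\partial t-\rho(q)$ a.e. Thus the $H_i$ are closed subgroups. They decrease, because a face splits into two faces of the next codimension. The group $H_n$ is trivial, and we put $H_i=\{1\}$ for $i>n$. The identity $[a^F,b^{F'}]=[a,b]^{F\cap F'}$ gives $[H_i,H_j]\subset H_{i+j}$ when $i+j\le n$, and hence for all $i,j$. The pairs $(1,u)$ with $u$ constant form a central torus $\mathbb T^d\subset H_k$.

**Step 2: small elements lift.** Let $1\le i\le k$. We show that every $g\in G_i$ close to $1$ has a lift $(g,u)\in H_i$, with $u\to0$ as $g\to1$.

Let $F=\{v\in V:v_1=\dots=v_i=0\}$ and $F_0=F\cap C$. Put
$$\beta=\rho(g^{F_0}\nu_C)-\rho(\nu_C).$$
Identity (4) for $\partial^n\theta$ is an almost sure identity between values of $\rho$ on subcubes of $\nu_V$. By (ii), it also holds for $g^F\nu_V$. The cubes on the right side of (4) miss $F$. Subtracting the two identities therefore gives
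$$\beta[\mathbf 0,\mathbf 1]=\beta[\mathbf 0,w^i].$$
The vertex sets of these two cubes are down-sets with intersection $F_0$. So $\beta$ is $\mathcal X_{F_0}$-measurable, by Lemma 5(c).

In the same way, apply $g^F$ to the cocycle identity for $\partial^n\theta$ in each direction $j>i$ and subtract. This shows that $\beta$ is a cocycle on cubes of dimension $n-i\ge1$. Moreover $\beta\to0$ in measure as $g\to1$, by continuity of translation in $L^1(\mu)$.

Now apply Lemma 6 to each coordinate of $\beta$, using the tower of height $0$ and the stable $\sigma$-algebra $\mathcal X$. It gives $\beta=\partial^{n-i}(u\circ\nu)$ with $u$ small. This is (9) for $F_0$. Permutations and reflections of the cube preserve $\mu$, and they change $\rho$ and the alternating sums by the same sign. So (9) holds for every face of codimension $i$.

**Step 3: the Lie group.** By Step 2, each projection $H_i\to G_i$ is open. If $(1,u)\in H_1$, then $\partial^k(u\circ\nu)=0$. If $u$ is also small, it is constant by Lemma 3. So $H_1/\mathbb T^d\to G$ is open with discrete kernel, and hence is a local isomorphism. Therefore $H_1$ is locally compact, and it is a Lie group by the theorem of Iwasawa and Gleason.

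Let $\tilde G$ be the universal cover of the identity component of $H_1$. Let $\tilde G_i$ be its connected subgroup with the Lie algebra of $H_i$, and put $\tilde G_0=\tilde G$. This is a filtration with $\tilde G_{k+1}=\{1\}$. Write $a\mapsto(\bar a,u_a)$ for the map $\tilde G\to H_1$. Since each $G_i$ is simply connected, we have central extensions
$$0\to\mathbb R^d\to\tilde G_i\to G_i\to1\qquad(i\le k),$$
and $u_t=t\bmod\mathbb Z^d$ for $t\in\mathbb R^d$.

**Step 4: the lattice.** Choose a jointly Borel version of $u_a(z)$. The identity
$$u_{ab}(z)=u_a(\bar bz)+u_b(z)$$
holds for a.e. $(a,b,z)$. Fix a point $z_0=\bar b_0o$ at which it holds for a.e. $(a,b)$, and define $\Psi(b)=u_{bb_0^{-1}}(z_0)$. Then
$$\Psi(ab)-\Psi(b)=u_a(\bar bo)\tag{10}$$
for a.e. $(a,b)$. Both sides are continuous in $a$ for local convergence in measure. So (10) holds for every $a$ and a.e. $b$.

Let $\Delta\le\tilde G$ be the preimage of $\Gamma$. For $\gamma\in\Delta$, equation (10) shows that $b\mapsto\Psi(b\gamma)-\Psi(b)$ is a.e. invariant under each left translation. Hence
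$$\Psi(b\gamma)=\Psi(b)+\lambda(\gamma)\tag{11}$$
for a.e. $b$, where $\lambda:\Delta\to\mathbb T^d$ is a homomorphism. On the open subgroup $\mathbb R^d$ of $\Delta$, it is reduction modulo $\mathbb Z^d$.

Take a Borel section $\zeta:Y\to\tilde G$. By Fubini, $\Psi(\zeta(z)\gamma)-\lambda(\gamma)$ agrees a.e. with a Borel function of $z$ alone. So we may change $\Psi$ on a null set to make (11) hold everywhere. We then use (10) to fix everywhere-defined versions of the $u_a$.

Put $\tilde\Gamma=\ker\lambda$. It meets $\mathbb R^d$ in $\mathbb Z^d$ and maps onto $\Gamma$. Thus $\tilde Y=\tilde G/\tilde\Gamma$ is a filtered nilmanifold of degree at most $k$. By (11), $\Psi$ descends to $\tilde Y$, and
$$J:\tilde Y\to Y\times\mathbb T^d,\qquad J(b\tilde\Gamma)=(\bar bo,\Psi(b)),$$
is a Borel isomorphism. By (10), it carries the action of $a$ to that of $(\bar a,u_a)$.

**Step 5: the polynomial orbit.** Since $\tilde G_n$ is trivial, Lemma 8(a) shows that $\tilde G^{[n]}\cap\Delta^C$ is generated by elements $a^F$ with $a\in\Delta$ and $\dim F\ge1$. Hence
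$$\partial\lambda(\gamma)=0\qquad\text{for all }\gamma\in\tilde G^{[n]}\cap\Delta^C.\tag{12}$$
By (11) and (12), there is a Borel function $\rho'$ on $G^{[n]}o$ such that
$$\partial\Psi(b)=\rho'(\bar bo)\qquad\text{for every }b\in\tilde G^{[n]}.\tag{13}$$
By (10), $\rho'$ satisfies (9) for $(\bar a,u_a)$ whenever $a\in\tilde G_i$. So $\rho-\rho'$ is a.e. invariant under the generators of $G^{[n]}$. That group is transitive on the orbit, so $\rho-\rho'$ is constant $\mu$-a.e.

Lift the coefficients of $g_p$ to obtain a polynomial $\tilde g_p$ in $\tilde G$. We first make it periodic modulo $\tilde\Gamma$. For $t\in\mathbb Z$, the element
$$\gamma_p(t)=\tilde g_p(t)^{-1}\tilde g_p(t+p)$$
lies in $\Delta$. Let $b$ and $b'$ be the images under $\tilde g_p$ of an integer $k$-cube and of its translate by $p$. Both $(b,b)$ and $(b,b')$ lie in $\tilde G^{[n]}$, so $(1,b^{-1}b')$ does too. By (12), all $k$-th differences of $\lambda\circ\gamma_p$ vanish.

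Thus $\lambda\circ\gamma_p$ is the reduction of an $\mathbb R^d$-valued polynomial $r$ of degree less than $k$. Choose an $\mathbb R^d$-valued polynomial $q$ of degree at most $k$ with $q(t+p)-q(t)=-r(t)$. Since $\mathbb R^d$ is central and lies in $\tilde G_k$, we may replace $\tilde g_p$ by $\tilde g_pq$. Now $\tilde g_p(t)\tilde\Gamma$ is $p$-periodic.

Let $\tilde\nu:A\to\tilde Y$ be the limit of these maps. It lifts $\nu$, and by Lemma 8(b) it sends every cube into $\tilde G^{[n]}o$. So (13) gives $\partial^n(\Psi\circ\tilde\nu)=\rho'(\nu_C)$. Hence $\partial^n(\theta-\Psi\circ\tilde\nu)$ is a constant cocycle, and so it is zero. By Lemma 3,
$$\theta-\Psi\circ\tilde\nu=c+[P],$$
where $c\in\mathbb R^d$ and $P$ is represented by polynomials $P_p$ of degree at most $k$ with coefficients in $\mathbb Z^d$.

Multiply $\tilde g_p(t)$ by the central polynomial $c+P_p(t)/p$. This preserves periodicity, and afterwards
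$$J\circ\tilde\nu=(\nu,\theta)\quad\text{a.e.}$$
This proves (i).

**Step 6: invariance.** Now let $V$ be a grid of any dimension. For $q\in Y^V$, let $E(q)$ be the set of $t\in(\mathbb T^d)^V$ that satisfy $\partial t=\rho(q)$ on every $(k+1)$-dimensional subcube of $V$. It is either empty or a coset of a fixed closed subgroup. Almost surely, $\theta_V\in E(\nu_V)$.

An element of $E(q)$ is determined by its entries at the vertices with $|v|\le k$. By Lemma 5(a) and (b), these entries of $\theta_V$ are jointly uniform given $\nu_V$. So the conditional law of $\theta_V$ given $\nu_V$ is Haar measure on the coset $E(\nu_V)$.

Let $1\le i\le k$ and $(g,u)\in H_i$, and let $F\subset V$ be a face of codimension $i$. It meets each $(k+1)$-dimensional subcube in a disjoint union, possibly empty, of faces of codimension $i$. By (9), the map $(g,u)^F$ therefore translates $E(q)$ onto $E(g^Fq)$ for a.e. $q$. Since $g^F$ preserves the law of $\nu_V$, it follows that $(g,u)^F$ preserves the law of $(\nu,\theta)_V$.

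Transport this by $J$ to obtain (ii) for $1\le i\le k$. The case $i>k$ is trivial. The case $i=0$ follows by splitting $V$ into three faces of codimension one. ∎

## 7. Proof of the theorem

It remains to pass from polynomial orbits to linear ones without raising the step.

**Lemma 10.** *Let $G/\Gamma$ be a filtered nilmanifold of degree at most $s$, where $s\ge1$, and let $F:G/\Gamma\to\mathbb D$ be smooth. There are an $s$-step nilmanifold $G'/\Gamma'$ and a smooth $F':G'/\Gamma'\to\mathbb D$ with the following property. For every polynomial $g$ there are $a\in G'$ and $x\in G'/\Gamma'$ such that $F(g(n)\Gamma)=F'(a^nx)$ for all $n\in\mathbb Z$.*

*Proof.* Form $\mathcal P\rtimes\mathbb R$ using the shifts $S^rgS^{-r}=g(\cdot+r)$. Put
$$G'=\mathcal P^+\rtimes\mathbb R,\qquad\Gamma'=\Lambda^+\rtimes\mathbb Z.$$
The generator of the shifts acts on $\bigoplus_it^i\mathfrak g_i$ as $d/dt$. It follows that $G'$ is normal in $\mathcal P\rtimes\mathbb R$. It also follows that, for $m\ge2$, the $m$-th term of the lower central series of the Lie algebra of $G'$ lies in $\bigoplus_it^i\mathfrak g_{i+m}$. With Lemma 8(c), this shows that $G'/\Gamma'$ is an $s$-step nilmanifold.

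On the closed submanifold $\mathcal P^+/\Lambda^+$, define $F'(b\Gamma')=F(b(0)\Gamma)$. Extend $F'$ to a smooth $\mathbb D$-valued function on $G'/\Gamma'$.

Given $g$, regard $g_0=g(0)$ as a constant element of $\mathcal P^+$. Put $h=gg_0^{-1}$, $a=h^{-1}Sh\in G'$ and $x=g_0\Gamma'$. Then
$$a^nx=h^{-1}S^ng\,\Gamma'=h^{-1}g(\cdot+n)\,\Gamma'.$$
The polynomial $h^{-1}g(\cdot+n)$ lies in $G'\cap\mathcal P=\mathcal P^+$, and its value at $0$ is $g(n)$. ∎

*Proof of the theorem.* Enumerate the $s$-step nilmanifolds as $Y_1,Y_2,\dots$, and fix a Riemannian metric on each. Suppose the theorem fails for some $\delta$. Then for each $j$ there is $f_j:[N_j]\to\mathbb D$ with $\|f_j\|_{U^{s+1}[N_j]}\ge\delta$ such that
$$\big|\mathbb E_{n\in[N_j]}f_j(n)\overline{F(a^nx)}\big|<1/j\tag{14}$$
for all linear orbits $a^nx$ and all $j$-Lipschitz $\mathbb D$-valued functions $F$ on $Y_1,\dots,Y_j$.

Since $\max|f_j|\ge\delta$, Fourier inversion on $\mathbb Z/N_j$ gives a linear phase whose correlation with $f_j$ is at least $\delta/N_j$. So (14), applied to the circle, forces $N_j\to\infty$.

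Choose primes $p_j$ with $2^{s+1}N_j\le p_j\le2^{s+2}N_j$, and pass to a subsequence on which they are distinct. Extend $f_j$ by zero to $\mathbb Z/p_j$. Then
$$\|f_j\|_{U^{s+1}(\mathbb Z/p_j)}\ge\delta N_j/p_j\ge2^{-s-2}\delta.$$
Form $A$ from these primes and let $f=\lim f_j$. By Lemma 1, $\mathbb E(f|\mathcal Z_s)\ne0$. By Proposition 7, $\mathbb E(f|\mathcal X)\ne0$ for some tower of height $s$.

Apply Proposition 9 to this tower. Smooth functions are dense in $L^2(G/\Gamma)$, so there is a smooth $F:G/\Gamma\to\mathbb D$ with $\int f\,\overline{F\circ\nu}\ne0$. Hence there is $c>0$ such that, for infinitely many $j$,
$$\big|\mathbb E_{n\in[N_j]}f_j(n)\overline{F(g_{p_j}(n)\Gamma)}\big|\ge c.$$
By Lemma 10, $F(g_{p_j}(n)\Gamma)=F'(a_j^nx_j)$, where the $s$-step nilmanifold and the smooth function $F'$ do not depend on $j$. For large $j$ this contradicts (14). ∎
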